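\documentclass[english,thm-restate]{lipics-v2021}

\nolinenumbers
\hideLIPIcs

\usepackage{tcolorbox}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rch}{\mathrm{rch}}
\newcommand{\Rop}{\operatorname{Rop}}
\newcommand{\Cr}{\operatorname{Cr}}

\title{Knots of positive reach, linear ropelength, and the thickening of polygons}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc{Theory of computation $\rightarrow$ Computational geometry}
\keywords{Reach, Ropelength, Crossing number, Separators, Polynomial partitioning}

\begin{document}

\maketitle

\begin{abstract}
We prove two results on how large the reach of a curve can be made within its isotopy class.

Firstly, every knot that has a diagram with $n\geq 1$ crossings is isotopic to a curve of reach at least one and length $O(n)$, contained in a ball of radius $O(n^{1/3})$. Hence the ropelength is at most linear in the crossing number, as has long been conjectured. The best earlier bound known to us is $O(n\log^5 n)$. Both new bounds are optimal up to a constant factor.

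Secondly, every polygonal knot with $n$ edges is isotopic to a curve of reach at least one and length $O(n^{3/2+\epsilon})$, although its crossing number may be quadratic in $n$. The exponent $3/2$ cannot be lowered.
\end{abstract}

\section{Introduction}

The reach $\rch(\M)$ of a closed set $\M\subset\R^d$, defined by Federer \cite{Federer}, is the largest $r$ such that every point at distance less than $r$ from $\M$ has a single closest point in $\M$. It is usually treated as a property of one given embedding. Here we fix only the isotopy class and ask how favourable the reach can be. For curves in $\R^3$ the relevant quantity is the \emph{ropelength} of a knot or link $K$,
\[
\Rop(K)=\inf\big\{\operatorname{length}(\M)/\rch(\M) \;\big|\; \M \text{ is a } C^{1,1} \text{ representative of } K\big\}.
\]
We determine its worst-case growth in terms of the crossing number $\Cr(K)$ and, up to an $\epsilon$ in the exponent, in terms of the number of edges of a polygonal representative.

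\paragraph*{Previous work}

\subparagraph{Reach and thickness}
A compact submanifold without boundary has positive reach exactly when it is $C^{1,1}$, see Federer \cite{Federer}, Lytchak \cite{Lytchak}, and the quantitative treatment of Lieutier and Wintraecken \cite{LW}. The last paper also shows that the reach of any compact set is determined either locally or by a bottleneck. For smooth knots this is the thickness formula of Litherland et al.\ \cite{LSDR}. Cantarella, Kusner and Sullivan \cite{CKS02} proved that the infimum defining $\Rop(K)$ is attained.

\subparagraph{Lower bounds}
Buck and Simon \cite{BS} showed that $\Rop(K)\geq c\Cr(K)^{3/4}$, and this exponent is attained by some torus knots \cite{CKS98}. Diao \cite{Diao} proved that $\Rop(K)\geq c\Cr(K)$ for every alternating knot.

\subparagraph{Upper bounds}
A quadratic bound was given by Cantarella, Faber and Mullikin \cite{CFM}. Diao, Ernst and Yu \cite{DEY} obtained $O(\Cr(K)^{3/2})$. Diao, Ernst, Por and Ziegler \cite{DEPZ} reached $O(\Cr(K)\log^5\Cr(K))$ by subdividing the diagram recursively. Linear bounds were known for special families, such as Conway algebraic knots \cite{DE}. Whether one holds for all knots is a long-standing question, see \cite{DEY,DEPZ}. A polygon with $n$ edges has a diagram with $O(n^2)$ crossings, so for polygons these results give a roughly quadratic bound.

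\paragraph*{Motivation and related work}

Reconstruction theorems ask for a sample that is dense at the scale of the reach \cite{BCY,NSW}. For a $k$-manifold the size of such a sample is of order $\operatorname{vol}(\M)/\rch(\M)^k$. The ropelength thus measures how many points these theorems need for the best representative of a knot type. Our results compare this number with the two standard discrete descriptions of a knot, diagrams and polygons.

\subparagraph{Layouts of graphs}
When the isotopy class may be changed, thick embeddings are well understood, starting with Kolmogorov and Barzdin \cite{KB}; see Gromov and Guth \cite{GG} for higher dimensions and Leighton and Rosenberg \cite{LR} for three-dimensional layouts based on separators. The wires in such layouts may be routed in any way that avoids collisions. For knots each bundle of wires has to form a prescribed tangle.

We deal with this in two steps. We show that a \emph{layered} tangle, one whose $w$ strands lie in parallel planes, can be built in a lattice cube of side $O(\sqrt w\log w)$. We then cut the knot in such a way that a bounded number of layered tangles repairs each cut, however complicated the pieces have become. A cut through a diagram with $n$ crossings meets about $n^{1/2}$ strands. Its repair therefore adds only about $n^{1/4}$ to the sides of a box of side $n^{1/3}$.

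Several ingredients are borrowed. Circle separators for disc packings are due to Miller et al.\ \cite{MTTV}, and we follow the proof of Har-Peled \cite{HP}. Balancing the boundary of a piece along with its interior goes back to Frederickson \cite{Fre}. Induction over all boxes of bounded aspect ratio comes from the layouts of Leiserson \cite{Lei} and Valiant \cite{Val}. Aronov and Sharir \cite{AS} used polynomial partitioning to control how lines in space pass over each other, also with exponent $3/2$.

\subparagraph{Contribution}
Our main result is the following.

\begin{restatable}{theorem}{ThmCrossings}\label{thm:crossings}
There is a constant $C$ with the following property. Let $K$ be a knot or link that has a diagram with $n\geq1$ crossings, in which every component takes part in a crossing. Then $K$ has a $C^{1,1}$ representative of reach at least $1$ and length at most $Cn$ that lies in a ball of radius $Cn^{1/3}$.
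\end{restatable}

With the lower bounds of \cite{BS,Diao} this gives:

\begin{corollary}
There are constants $c,C>0$ such that every non-trivial knot satisfies
\[
c\Cr(K)^{3/4}\leq\Rop(K)\leq C\Cr(K),
\]
and every non-trivial alternating knot satisfies $c\Cr(K)\leq\Rop(K)\leq C\Cr(K)$.
\end{corollary}

For polygons one can do better than counting crossings.

\begin{restatable}{theorem}{ThmPolygons}\label{thm:polygons}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that every polygonal knot or link with $n$ edges is isotopic to a $C^{1,1}$ curve of reach at least $1$ and length at most $C_\epsilon n^{3/2+\epsilon}$ that lies in a ball of radius $C_\epsilon n^{1/2+\epsilon}$.
\end{restatable}

\begin{remark}
The $(p,p+1)$ torus knot can be made from $2p+2$ edges \cite{Jin} and has crossing number $p^2-1$ \cite{Mur}. By \cite{BS} its ropelength is at least $cp^{3/2}$, so the exponent $3/2$ is optimal. The unit tube around a curve of reach at least $1$ and length $\ell$ has volume $\pi\ell$. Hence the exponents $1/3$ and $1/2$ of the radii are optimal too. We do not know whether $\epsilon$ can be removed, and we have not tried to make the constants small.
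\end{remark}

The two theorems are proved in the main text. The lemmas come with short sketches, and their complete proofs are in Appendix \ref{app:proofs}.

\section{Preliminaries}

This section fixes our conventions on lattice links and tangles, and states the two classical tools that we use.

\subsection{Lattice links}

\begin{tcolorbox}
The coordinates of $\R^3$ are $(x,y,z)$ and \emph{vertical} means parallel to the $z$-axis. Constants $c,C$ and those in $O(\cdot)$ are absolute unless they carry a subscript. We write $[Q]=\{0,\dots,Q-1\}$ and $\omega(w)=\sqrt{w+2}\,\log(w+2)$.
\end{tcolorbox}

A \emph{lattice} link or tangle is one made of unit edges of $\Z^3$. It suffices to construct lattice links, by the following well-known fact.

\begin{lemma}\label{lem:round}
A lattice link in $[0,a]^3$, $a\geq1$, is isotopic to a $C^{1,1}$ curve of reach at least $1$ and length $O(a^3)$ in a ball of radius $O(a)$.
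\end{lemma}

\subsection{Tangles}

A \emph{tangle} is a compact polygonal $1$-manifold in a slab $\R^2\times[z_0,z_1]$ that meets the two boundary planes exactly in its endpoints. In each plane we order the endpoints lexicographically, first by $x$ and then by $y$. Two tangles have the same \emph{type} if, after identifying their slabs, they are related by an ambient isotopy during which the endpoints keep their order.

The lexicographically increasing tuples of points form a convex set. So the endpoints can be brought to standard positions on the $x$-axis in a way that is unique up to homotopy, and our types are the usual types of unoriented tangles. A diagram is obtained from the projection $(x,y,z)\mapsto(x+\eta y,z)$ with $\eta>0$ small. At a crossing we say that the strand with the larger $y$ is \emph{behind} the other.

Equalities between tangles are equalities of types. We write $T'T$ for $T'$ stacked on top of $T$, and $T\otimes T'$ for $T'$ placed to the right of $T$, that is at larger $x$. A tangle is \emph{one-sided} if it has no bottom endpoints. A link is a one-sided tangle without endpoints. Bending the bottom ends of a tangle $T$ around the right of its diagram up to the top, without new crossings, gives a one-sided tangle $\widehat T$.

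\begin{definition}[Layered tangle]
A tangle is \emph{layered} if it has no closed components and has a diagram of the following kind: no component crosses itself, and the components can be ordered so that at every crossing the later one is behind the earlier one.
\end{definition}

Each component of a layered tangle can be pushed into its own plane $y=\text{const}$. Simple arcs in a strip with the same endpoints are isotopic, so we have:

\begin{observation}\label{obs:layered}
The type of a layered tangle is determined by the pairing of its endpoints and the order of its components.
\end{observation}

\subsection{Disc packings and polynomial partitions}

\begin{theorem}[Koebe \cite{Koebe}]\label{thm:koebe}
For every simplicial triangulation of the sphere there are discs in the plane with disjoint interiors, one for each vertex, such that the discs of adjacent vertices touch. The segments between the centres of these touching discs draw the given triangulation, up to a homeomorphism of $\R^2\cup\{\infty\}$.
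\end{theorem}

We write $Z(G)$ for the real zero set of a polynomial $G$.

\begin{theorem}[Guth \cite{Guth}]\label{thm:guth}
Given $m$ lines in $\R^3$ and an integer $D\geq1$, there is a non-zero polynomial $G$ of degree at most $D$ such that each component of $\R^3\setminus Z(G)$ meets $O(m/D^2)$ of the lines.
\end{theorem}

The number of these components is $O(D^3)$, see \cite{Warren}.

\section{Layered tangles in the lattice}

In this section we show that layered tangles take up little room.

\begin{definition}[Fitting in a box]
A \emph{box} is a triple $B=(a,b,c)$ of non-negative reals, and $B+e$ denotes $(a+e,b+e,c+e)$. A one-sided tangle with $w$ endpoints \emph{fits} in $B$ if its type has a lattice representative in $[0,a]\times[0,b]\times[0,c]$ whose endpoints lie over $[\lceil\sqrt w\,\rceil]^2$.
\end{definition}

A \emph{round} moves a finite set of points of $\Z^2$ along pairwise vertex-disjoint lattice paths, some of which may be constant. A sequence of $r$ rounds describes a lattice braid of height $r+1$: draw each round in its own horizontal plane and join the planes by vertical edges. The paths of a round are disjoint, so the type of this braid is that of the graph of the motion, for any timing within the rounds. A \emph{column} is the set of all our points with a given $x$-coordinate.

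\begin{lemma}\label{lem:move}
Any subset of $[Q]^2$ can be moved to any other subset of the same size in $O(Q)$ rounds inside $[2Q]^2$, by a motion that preserves the lexicographic order and thus describes the trivial braid.
\end{lemma}

\begin{lemma}\label{lem:layered}
Let $T$ be a one-sided tangle that fits in $B$, and let $\Lambda$ be a layered tangle with at most $w$ endpoints such that $\Lambda T$ is defined. Then $\Lambda T$ fits in $B+O(\omega(w))$.
\end{lemma}

\begin{proof}[Main idea of the proofs of Lemmas \ref{lem:move} and \ref{lem:layered}]
The $w$ strands are stored in a square of side $\sqrt w$, and one round can move a whole column. In this way an arbitrary subset of the strands can be passed behind all the others in $O(\sqrt w)$ rounds. A logarithmic number of such passes sorts the strands by layer.
\end{proof}

We say that $B$ \emph{splits} into $B_1$ and $B_2$ if the three boxes agree in two entries and the remaining entry of $B$ is the sum of those of $B_1$ and $B_2$.

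\begin{lemma}\label{lem:pack}
Let $B$ split into $B_1$ and $B_2$. If the one-sided tangles $T_1,T_2$ fit in $B_1,B_2$ and have at most $w$ endpoints together, then $T_1\otimes T_2$ fits in $B+O(\omega(w))$.
\end{lemma}

It is essential that the losses in these lemmas are additive. A constant factor at each level of the recursion would destroy the linear bound.

\begin{definition}[Assembly]
A list of tangles $T_1',\dots,T_l'$ is an \emph{$(r,w)$-assembly} of $T_1,\dots,T_k$ if the $T_j'$ can be written as expressions in stacking and $\otimes$ such that, in all these expressions together:
\begin{itemize}
\item each $T_i$ occurs exactly once as a factor, and all other factors are layered;
\item there are at most $r$ factors, and they have at most $w$ endpoints in total.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:assembly}
Let $T_1',\dots,T_l'$ be an $(r,w)$-assembly of $T_1,\dots,T_k$. If $\widehat{T_1}\otimes\dots\otimes\widehat{T_k}$ fits in $B$, then $\widehat{T_1'}\otimes\dots\otimes\widehat{T_l'}$ fits in $B+O(r\,\omega(w))$.
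\end{lemma}

\begin{proof}[Sketch of proof]
Once all ends are bent upwards, both operations amount to stacking a layered tangle on top.
\end{proof}

The following crude bound will start our inductions.

\begin{lemma}\label{lem:crude}
If $T_1,\dots,T_l$ consist of $t$ straight segments in total, then $\widehat{T_1}\otimes\dots\otimes\widehat{T_l}$ fits in a cube of side $O(t^4)$.
\end{lemma}

\section{Cutting a link into pieces}

In this section we associate a tangle to each part of a link and describe the effect of a cut. Let $L$ be a polygonal link whose projection to the $xy$-plane has finitely many multiple points, and which has no vertical edge. A point of $L$ is \emph{regular} if it is not a vertex and no other point of $L$ lies on the vertical line through it.

\begin{definition}[Piece]
A \emph{piece} is a compact $1$-dimensional submanifold $S\subset L$ whose ends are regular points, each marked \emph{up} or \emph{down}. We write $w(S)$ for the number of ends. Take a slab that contains $L$ in its interior. The tangle $T(S)$ is obtained by joining each end of $S$ to the top or bottom of the slab, according to its mark, by a vertical segment.
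\end{definition}

\subparagraph{Circular cuts}
Let all ends of $S$ be marked up. Take a circle in the plane that misses the projected ends and meets the projection of $S$ only transversally, at projections of regular points. It cuts $S$ into an inner piece $S_1$ and an outer piece $S_2$. We mark all their ends up.

\subparagraph{Prismatic cuts}
These are needed only for Theorem \ref{thm:polygons}. A \emph{prism} is an open set
\[
\sigma=\{(x,y,z)\mid x\in I,\ f_-(x)<y<f_+(x),\ g_-(x,y)<z<g_+(x,y)\},
\]
where $I$ is an open interval and the functions $f_-<f_+$ and $g_-<g_+$ are continuous or identically infinite. Its \emph{base} is its projection to the plane. Its \emph{floor} and \emph{ceiling} are the graphs of $g_-$ and $g_+$ over the base.

We call $\sigma$ \emph{transverse} if $L\cap\partial\sigma$ is a finite set of regular points, none of which has $L\cap\sigma$ on both of its sides along $L$. The closure $S_\sigma$ of $L\cap\sigma$ is then a piece. We mark its ends on the floor down and all its other ends up.

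A prism $\sigma$ is divided into two prisms $\sigma_1,\sigma_2$ by a surface of the form $\sigma\cap\{x=x_0\}$, $\sigma\cap\{y=f(x)\}$ or $\sigma\cap\{z=g(x,y)\}$, where $x_0\in I$, and $f,g$ are continuous with $f_-<f<f_+$ and $g_-<g<g_+$. Suppose that all three prisms are transverse and that no point of $L\cap\partial\sigma$ lies in the closure of the dividing surface. Then we speak of a \emph{prismatic cut} of $S=S_\sigma$ into $S_1=S_{\sigma_1}$ and $S_2=S_{\sigma_2}$.

\begin{lemma}\label{lem:cut}
For a circular or prismatic cut, $T(S)$ is an $\big(O(1),O(w(S_1)+w(S_2))\big)$-assembly of $T(S_1)$ and $T(S_2)$.
\end{lemma}

\begin{proof}[Sketch of proof]
For a circular cut, lift the inner piece above the outer one. All that remains beside it are the vertical segments at the ends of the outer piece, and these can be pushed away in the directions $\pm y$. The topology of the region occupied by the piece plays no role. Prismatic cuts are similar.
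\end{proof}

\section{From crossings to reach}

In this section we prove Theorem \ref{thm:crossings}. We first put the diagram in a position where circles are good separators.

\begin{lemma}\label{lem:model}
Let $K$ and $n$ be as in Theorem \ref{thm:crossings}. There are a polygonal representative $L$ of $K$ with $12n$ edges and a family of discs in the plane with disjoint interiors such that each edge projects onto a radius of one of the discs. Each disc receives at most four edges, and all multiple points of the projection are centres of discs.
\end{lemma}

Fix such an $L$. All ends in this section are marked up. For a piece $S$, let $m(S)$ be the number of edges of $L$ that it meets, and define its \emph{size} by
\[
N(S)=m(S)+w(S)^{7/4}.
\]
The exponent is below $2$ so that a cut barely increases the total size. It is above $3/2$ so that $\sqrt{w(S)}$ is much smaller than $N(S)^{1/3}$.

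\begin{lemma}\label{lem:separator}
Every piece $S$ of size $N\geq100$ has a circular cut into non-empty pieces $S_1,S_2$ with
\[
w(S_i)\leq CN^{4/7}\qquad\text{and}\qquad N(S_i)\leq\lambda_iN+CN^{13/14},
\]
where $\lambda_1+\lambda_2=1$ and $\frac1{10}\leq\lambda_i\leq\frac9{10}$.
\end{lemma}

\begin{proof}[Sketch of proof]
Give weight $1$ to each edge and weight $w(S)^{3/4}$ to each end. Take a smallest disc that carries a tenth of the weight, and enlarge it by a random factor between $1$ and $2$.
\end{proof}

\ThmCrossings*

\begin{proof}
Call a box \emph{fat} if its largest entry is at most ten times its smallest. For a constant $A\geq1$ put
\[
V(N)=AN\big(2-N^{-1/30}\big).
\]
This function is increasing for $N\geq1$, and $AN\leq V(N)\leq2AN$. We claim that, for a suitable absolute $A$,
\begin{equation}\label{eq:claim}
T(S)\text{ fits in every fat box of volume at least }V(N(S))
\end{equation}
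for every non-empty piece $S$. The possible sizes form a well-ordered set, so we may use induction on $N=N(S)$. We first carry out the inductive step for $N>N_0$, where $N_0$ is a large constant that does not depend on $A$.

Let $B$ be a fat box of volume at least $V(N)$. Its entries are at least $(N/100)^{1/3}$. Cut $S$ as in Lemma \ref{lem:separator}. By Lemmas \ref{lem:pack}, \ref{lem:assembly} and \ref{lem:cut}, there is an $e=O(N^{2/7}\log N)$ with the following property: if a box $B'$ splits into two boxes in which $T(S_1)$ and $T(S_2)$ fit, then $T(S)$ fits in $B'+e$. Put
\[
\delta=\frac{e}{(N/100)^{1/3}}=O\big(N^{-1/21}\log N\big),\qquad B'=(1-\delta)B.
\]
For large $N_0$ we have $\delta<1$. No entry of $B'+e$ exceeds the corresponding entry of $B$.

Split the largest entry of $B'$ in the ratio $\lambda_1:\lambda_2$. Since $\lambda_i\geq\frac1{10}$, the resulting boxes $B_i$ are fat. Their volumes satisfy
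\begin{equation}\label{eq:have}
\operatorname{vol}(B_i)\geq\lambda_i(1-\delta)^3\,V(N).
\end{equation}
On the other hand $N(S_i)\leq\lambda_iN(1+O(N^{-1/14}))$, and in particular $N(S_i)\leq0.95N$ for large $N_0$. Therefore
\begin{align}
V(N(S_i))&\leq A\lambda_iN\big(1+O(N^{-1/14})\big)\big(2-(0.95N)^{-1/30}\big)\nonumber\\
&\leq\lambda_i\big(1+O(N^{-1/14})\big)\big(1-cN^{-1/30}\big)\,V(N),\label{eq:need}
\end{align}
with $c=(0.95^{-1/30}-1)/2>0$. The term $N^{-1/30}$ dominates both $N^{-1/14}$ and $\delta$. So for large $N_0$ the right-hand side of \eqref{eq:need} is smaller than that of \eqref{eq:have}. By induction $T(S_i)$ fits in $B_i$, and hence $T(S)$ fits in $B$.

If $N\leq N_0$, then $T(S)$ consists of at most $m(S)+2w(S)\leq2N_0$ segments. By Lemma \ref{lem:crude} it fits in a cube of side $O(N_0^4)$. We now choose $A$ so large that $(A/100)^{1/3}$ exceeds this side. This proves \eqref{eq:claim}.

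The piece $S=L$ has size $12n$. So $K$ has a lattice representative in a cube of side $(24An)^{1/3}$, and Lemma \ref{lem:round} finishes the proof.
\end{proof}

\section{From edges to reach}

In this section we prove Theorem \ref{thm:polygons}. Circles are replaced by algebraic surfaces, and the regions between these are divided into prisms. A polygonal link is \emph{generic} over a field $k\subset\R$ if the coordinates of its vertices are algebraically independent over $k$. For countable $k$ this can be achieved by an arbitrarily small perturbation, which preserves the isotopy class.

\begin{lemma}\label{lem:partition}
Let $L$ be generic over $\Q$, let $E$ be a set of its edges, and let $D\geq1$ be an integer. There is a non-zero polynomial $G$ of degree at most $D$ with the following property. For each component $W$ of $\R^3\setminus Z(G)$ there is a subset $E_W\subset E$ of size $O(|E|/D^2+D^3)$ such that the edges in $E\setminus E_W$ miss $W$, and still do so after any sufficiently small perturbation of $L$.
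\end{lemma}

\begin{lemma}\label{lem:cells}
To each non-zero polynomial $P$ one can assign a family of disjoint prisms in $\R^3\setminus Z(P)$, called the \emph{cells} of $P$, such that the only cell of $1$ is $\R^3$ and the following holds. Suppose that $P$ divides $P'$ and that $\deg P'\leq d$, where $d\geq1$.
\begin{enumerate}
\item $P'$ has $O(d^7)$ cells, and each lies in a cell of $P$.
\item Let $L$ be generic over a field containing the coefficients of $P$ and $P'$. Then each cell of $P$ is transverse, and is divided by successive prismatic cuts into the cells of $P'$ that it contains. Each edge of $L$ has $O(d^4)$ points in total on the boundaries of the prisms that occur.
\end{enumerate}
\end{lemma}

\begin{proof}[Main idea of the proofs of Lemmas \ref{lem:partition} and \ref{lem:cells}]
The first is Theorem \ref{thm:guth}, together with the fact that only $O(D^3)$ generic edges can be in special position with respect to $G$. For the second we take the open cells of a cylindrical algebraic decomposition \cite{BPR}.
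\end{proof}

\ThmPolygons*

\begin{proof}
Let $L$ be the given link, perturbed so as to be generic over $\Q$. Fix an integer $J\geq1$ and put $D=\lceil n^{1/(2J)}\rceil\geq2$.

We build a tree of depth $J$. Each node $v$ carries a polynomial $P_v$, a union $\Omega_v$ of components of $\R^3\setminus Z(P_v)$, and a set $E_v$ of edges that includes all edges meeting $\Omega_v$. At the root we take $1$, $\R^3$ and all edges. At a node $v$ of depth less than $J$ we apply Lemma \ref{lem:partition} to $E_v$ and obtain a polynomial $G_v$. For each of the $O(D^3)$ components $W$ of $\R^3\setminus Z(G_v)$, the node gets a child that carries $P_vG_v$, $\Omega_v\cap W$ and $E_W$. By induction, a node of depth $j$ satisfies
\[
\deg P_v\leq JD,\qquad |E_v|=O_J\big(D^{2(J-j)+3}\big).
\]
We now perturb $L$ once more, to make it generic over the field generated by the coefficients of all $G_v$. By Lemma \ref{lem:partition}, the edges outside $E_v$ still miss $\Omega_v$ if the perturbation is small.

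Let $U_v$ be the $\otimes$-product of the tangles $\widehat{T(S_\sigma)}$ over all cells $\sigma$ of $P_v$ that lie in $\Omega_v$, in some order. At the root, $U_v=L$. Let $R_j$ be the least side of a cube in which every $U_v$ of depth $j$ fits.

At depth $J$ there are $O_J(D^3)$ edges in $E_v$, each cut at $O_J(D^4)$ points. So the tangles $T(S_\sigma)$ of a leaf consist of $O_J(D^7)$ segments in total, and Lemma \ref{lem:crude} gives
\begin{equation}\label{eq:leaf}
R_J=O_J(D^{28}).
\end{equation}

Let $v$ have depth $j<J$. By Lemma \ref{lem:cells}, the cells of $P_v$ in $\Omega_v$ are divided by $O_J(D^7)$ prismatic cuts into the cells of $P_vG_v$ in $\Omega_v$. These are exactly the cells used by the children of $v$, and each is used by one child. Every piece that occurs has $O_J(D^4|E_v|)$ ends. Applying Lemma \ref{lem:cut} to each cut, we see that the tangles $T(S_\sigma)$ of $v$ form an $(r,w)$-assembly of those of its children, where
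\[
r=O_J(D^7),\qquad w=O_J\big(D^{2(J-j)+14}\big),\qquad\omega(w)=O_J\big(D^{J-j+8}\big).
\]

By adding empty tangles we may assume that there are $\kappa^3$ children, with $\kappa=O(D)$. We use Lemma \ref{lem:pack} to combine their tangles into rows of $\kappa$, the rows into slabs, and the slabs into a cube. Their product then fits in a cube of side $\kappa R_{j+1}+O(\kappa^2\omega(w))$. Lemma \ref{lem:assembly} now yields
\[
R_j\leq CD\,R_{j+1}+O_J\big(D^{J-j+15}\big).
\]
The number of cells enters only the additive term, so it does not compound from level to level. With \eqref{eq:leaf} we get
\[
R_0=O_J\big(D^{J+28}\big)=O_J\big(n^{1/2+14/J}\big).
\]
It remains to take $J\geq42/\epsilon$ and to apply Lemma \ref{lem:round}.
\end{proof}

\appendix

\section{Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Round each corner by a quarter circle of radius $1/4$. This gives an isotopic embedded $C^{1,1}$ curve of length at most $(a+1)^3$, and such a curve has positive reach \cite{Federer,LW}.

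To make the reach uniform, let $p$ be a point at distance less than $1/4$ from the curve. Its closest points are determined by the pattern of edges within distance $4$ of a lattice point nearest to $p$. Up to translation, finitely many such patterns occur in lattice links. Choose one link for each pattern, and let $c>0$ be the minimum of $1/4$ and the reaches of these rounded links. Then every rounded lattice link has reach at least $c$, and we scale by $1/c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:move}]
Rounds can be reversed, so it suffices to move the point of rank $k=0,1,\dots$ to the target $(\lfloor k/Q\rfloor,\ k\bmod Q)$. Points of a column that slide together in the $x$-direction do so at equal speed.
\begin{enumerate}
\item For $i=Q-1,\dots,1$, slide the column $x=i$ to $x=2i$, using one round for each column.
\item A column has at most $Q$ points and their ranks are consecutive. So their targets lie in one column or in two consecutive columns. In the second case, move the points bound for the later column one unit to the right. They are the points with the largest $y$, so the order is preserved. This takes one round.
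\item Now all points of a column have the same target $x$-coordinate, and their target $y$-coordinates increase with their rank. Move them to these $y$-coordinates, one point per column in each round. First treat the points whose $y$ must decrease, by increasing rank, and then the others, by decreasing rank. No point meets another.
\item Going through the columns from left to right, slide each to its target $x$-coordinate. No point moves right, since a point that started at $x=i$ has rank less than $(i+1)Q$. The points already placed have smaller rank, so they lie to the left of the target column, or in it with smaller $y$. Hence the paths are free and the order is preserved.
\end{enumerate}
This takes at most $5Q$ rounds inside $[2Q]\times[Q]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:layered}]
Put $Q=\lceil\sqrt w\,\rceil$. We build $\Lambda$ on top of $T$, over the square $[8Q]^2$ and with height $O(\omega(w))$. Between the operations below we use Lemma \ref{lem:move} to bring the points to whatever positions are required next.

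\emph{One pass.} Let points of $[Q]^2$ be coloured red and blue. Perform the following $O(Q)$ rounds.
\begin{enumerate}
\item For $i=Q-1,\dots,0$, slide the column $x=i$ to $x=2i+1$.
\item Move all red points one unit to the left at the same time.
\item Increase the $y$-coordinate of each red point by $Q$, one point per column in each round, starting with the largest $y$.
\item Slide the red columns by $2Q$ to the right, starting with the rightmost.
\end{enumerate}
Two strands cross in the diagram when their values of $x+\eta y$ agree. This does not happen in steps 1 and 3, and never happens for strands of the same colour. In step 2 a red point crosses exactly the blue points of its column that have smaller $y$. In step 4 all red points have larger $y$ than all blue points. So at every crossing a red strand is behind a blue one, and at the end all red points come after all blue points.

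\emph{Two layers.} Consider any braid with red and blue strands in which every crossing has a red strand behind a blue one. Perform the pass for its bottom sequence of colours, and then the reverse of the pass for its top sequence of colours. The result again has only crossings of red behind blue. It induces the same permutation, because each colour keeps its order. By Observation \ref{obs:layered} it is the given braid, which therefore takes $O(Q)$ rounds.

\emph{Sorting.} Number the bottom endpoints of $\Lambda$ from $0$ onwards, following the order of the components. If both ends of a component are at the bottom, they get consecutive numbers, the left end first. We sort the strands by the binary digits of their numbers, starting with the most significant digit.

Before stage $j$, the strands that share their first $j-1$ digits form contiguous blocks. In stage $j$, within each block, the strands with $j$th digit $1$ move to the right behind those with $j$th digit $0$, and both groups keep their internal order. For all blocks together this is one braid with two layers. So the sorting takes $O(Q\log(w+2))$ rounds. At every crossing the strand with the larger number is behind, and two strands that start in the correct order never cross.

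\emph{Conclusion.} After sorting, two bottom ends of the same component are consecutive. Move the strand of the $i$th component present to $(\lfloor i/Q\rfloor,\ 2(i\bmod Q))$, counting from $i=0$, and its second strand, if there is one, to the next point in the $y$-direction. Join each such pair by a unit edge. This creates no crossings. The remaining strands are those that run from the bottom of $\Lambda$ to its top, sorted by layer.

Carry out the same construction upside down for the top endpoints, and join the two halves by Lemma \ref{lem:move}. The result is layered, with the same pairing and order as $\Lambda$. By Observation \ref{obs:layered} it is $\Lambda$. A last use of Lemma \ref{lem:move} puts the top endpoints in the required square.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pack}]
Let $B_1=(a_1,b_1,c_1)$ and $Q=\lceil\sqrt w\,\rceil+1$. According to the entry that is split, translate the lattice representative of $T_2$ by
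\[
(\lceil a_1\rceil+Q,\,0,\,0),\qquad(Q,\,\lceil b_1\rceil+1,\,0)\qquad\text{or}\qquad(Q,\,0,\,\lceil c_1\rceil+1).
\]
Prolong all ends vertically to a common height. The prolongations of $T_1$ lie in $x<Q$, while $T_2$ lies in $x\geq Q$. In each case $T_2$ can be translated arbitrarily far in the direction $+x$ without meeting $T_1$ and without changing the order of the endpoints. So the union is $T_1\otimes T_2$.

In the first two cases we slide the endpoints of $T_2$ back into $[2Q]^2$, keeping $x\geq Q$. We move one column, respectively one row, in each round, starting with the nearest. This takes at most $Q$ rounds and preserves the order. Lemma \ref{lem:move} then brings all endpoints to the required square. Each entry of $B$ has grown by $O(Q)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:assembly}]
We maintain a $\otimes$-product of one-sided tangles. Each of the following changes is made by stacking one layered tangle on top. Strands that are not mentioned run straight through it.
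\begin{itemize}
\item \emph{Appending a factor $\widehat\Lambda$, with $\Lambda$ layered.} Bending creates neither crossings nor closed components, so $\widehat\Lambda$ is layered.
\item \emph{Permuting the factors.} Place them in disjoint ranges of $y$ and slide them in the $x$-direction. Their endpoints trace a layered braid.
\item \emph{Replacing adjacent factors $\widehat X\otimes\widehat Y$ by $\widehat{X\otimes Y}$.} The latter is $\widehat X$ with $\widehat Y$ inserted between the top ends and the bent ends of $X$. It is obtained by sliding $\widehat Y$ behind the bent ends of $X$, which again traces a layered braid.
\item \emph{Replacing adjacent factors $\widehat X\otimes\widehat Y$ by $\widehat{XY}$.} Join the bent ends of $X$ to the top ends of $Y$ by nested arcs without crossings. Straightening the resulting zigzags places $X$ on top of $Y$.
\end{itemize}
Append the layered factors of the expressions, put all factors in the order in which they occur there, and evaluate the expressions. This takes $O(r)$ changes, and there are never more than $w$ endpoints. Apply Lemma \ref{lem:layered} to each change.
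\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crude}]
Put the diagrams in general position. Together they have $O(t^2)$ crossings and vertices. Slice them horizontally so that each slice contains at most one of these. Every slice is layered and has $O(t)$ endpoints. So the non-empty $T_i$ form an $(O(t^2),O(t^3))$-assembly of the empty list. Lemma \ref{lem:assembly} gives a cube of side $O(t^2\omega(t^3))=O(t^4)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
We use three facts. In them $\beta$ and $\beta'$ stand for layered braids.

(a) \emph{Let $X,Y$ be tangles in one slab such that every closed ray that starts on $Y$ and has direction $+y$ misses $X$. Then $X\cup Y=\beta(X\otimes Y)\beta'$.} Indeed, translate $Y$ in the direction $+y$ until a plane $y=\text{const}$ separates it from $X$. This causes no collisions and preserves the order of the endpoints. Then translate $Y$ far to the right. Its endpoints keep their order and pass behind those of $X$, so the traced braids are layered.

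(b) \emph{Let $S^\circ$ be obtained from a piece $S$ by trimming sufficiently short arcs at some ends. Then $T(S)=\beta\, T(S^\circ)\beta'$, and conversely.} Since the ends are regular, the vertical segments can slide along the trimmed arcs. Each endpoint stays in a small disc. Two endpoints can only cross in the diagram if they start with the same $x$, and then their $y$-coordinates stay apart. So the traced braids are layered, ordered by $y$. The same holds in the presence of further vertical strands that are disjoint from $T(S)$.

(c) \emph{Let $S$ be cut at regular points into $S_1$ and $S_2$, with all new ends marked up and the old marks kept. Trim $S_1$ and $S_2$ at all their ends. Then $T(S)=\Lambda\big(T(S_1^\circ)\cup T(S_2^\circ)\big)\beta'$ with $\Lambda$ layered.} To see this, push the short arc around each cut point vertically up. It becomes a small cap that joins two new ends. Treat the old ends as in (b). The components of $\Lambda$ lie over small discs around distinct points, so $\Lambda$ is layered, ordered by $y$, for the reason given in (b).

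\emph{Circular cuts.} Apply (c), and then lift the inner piece $S_1^\circ$ vertically until it is higher than $S_2^\circ$. This gives
\[
T(S_1^\circ)\cup T(S_2^\circ)=\big(\Pi_-\cup T(S_1^\circ)\cup\Pi_+\big)\,T(S_2^\circ).
\]
Here $\Pi_+$ consists of the vertical strands over those ends of $S_2^\circ$ whose $y$-coordinate is at least that of the centre of the circle, and $\Pi_-$ of those over the other ends. All these strands lie outside the circle, while $T(S_1^\circ)$ lies inside. So rays in the direction $+y$ from $\Pi_+$ miss $\Pi_-\cup T(S_1^\circ)$, and such rays from $T(S_1^\circ)$ miss $\Pi_-$. We apply (a) twice, note that $\Pi_\pm$ are trivial braids, and use (b) to return from $S_i^\circ$ to $S_i$.

\emph{Prismatic cuts by $x=x_0$ or $y=f(x)$.} The new ends lie over the boundaries of the new bases, so they are marked up. The old ends avoid the closure of the dividing surface, so they keep their marks. Apply (c). The trimmed pieces project into the two open bases. If $\sigma_2$ is the prism with the larger $x$, respectively the larger $y$, then (a) applies to $X=T(S_1^\circ)$ and $Y=T(S_2^\circ)$. We finish with (b).

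\emph{Prismatic cuts by $z=g(x,y)$.} Let $S_1$ be the lower piece. The ends of $S$ on the floor belong to $S_1$, and those on the ceiling belong to $S_2$. All other ends of $S$ lie over the boundary of the base. Each cut point is marked up in $S_1$ and down in $S_2$. Wherever the projections of the two pieces cross, $S_2$ is the higher one. So we can lift $S_2$ above $S_1$, inserting vertical segments at the cut points, and obtain
\[
T(S)=\big(\Pi\cup T(S_2)\big)\,T(S_1),
\]
where $\Pi$ consists of the vertical strands over those ends of $S_1$ that lie over the boundary of the base.

By (b) we may trim $S_2$, so that it projects into the open base. Let $\Pi_-$ consist of the strands of $\Pi$ with $x\in I$ and $y=f_-(x)$. Let $\Pi_+$ consist of the others, which have $x\notin I$ or $y=f_+(x)$. We now conclude exactly as for circular cuts.

In every case we have used $O(1)$ layered factors, each with $O(w(S_1)+w(S_2))$ endpoints.
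\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:model}]
The diagram is a $4$-regular graph on the sphere with $n$ vertices and $2n$ edges. Subdivide each edge into three. The resulting graph is simple and has $6n$ edges. Extend it to a simplicial triangulation and apply Theorem \ref{thm:koebe}. After reflecting the packing if necessary, the homeomorphism in that theorem preserves orientation, so the redrawn diagram still represents $K$.

Each of the $6n$ edges is now the union of two radii. Place all radii at height $0$. At each crossing, raise the common endpoint of the two radii of the overpass to height $1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:separator}]
Write $m=m(S)\leq N$ and $w=w(S)\leq N^{4/7}$. On each of the $m$ edges choose a regular point of $S$ that is not an end, and give it weight $1$. Give each end weight $w^{3/4}$. These points have distinct projections. They define a measure $\mu$ on the plane of total mass $N$, whose atoms have mass at most $N^{3/7}<N/10$.

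Let $\Delta(o,r)$ be a closed disc of least radius with mass at least $N/10$. Then $r>0$. The disc $\Delta(o,2r)$ is covered by nine squares of side $4r/3$, hence by nine discs of radius less than $r$. So for all $t\in(r,2r)$,
\[
N/10\leq\mu(\Delta(o,t))\leq9N/10.
\]

Choose $t$ uniformly in $(r,2r)$. Consider the at most $m$ discs of the packing that carry our edges and meet $\Delta(o,2r)$. One of radius at least $r$ contains a disc of radius $r$ inside $\Delta(o,4r)$, so there are at most $16$ of those. The others lie in $\Delta(o,4r)$, so their radii satisfy $\sum\rho_j^2\leq16r^2$. The circle $\partial\Delta(o,t)$ meets the $j$th of them with probability at most $2\rho_j/r$. By the Cauchy--Schwarz inequality, the expected number of discs met is at most $16+8\sqrt m\leq24\sqrt m$.

Choose a $t$ for which at most $24\sqrt m$ discs are met. We can avoid the finitely many values for which the circle is tangent to a projected edge or passes through a projected vertex or an atom of $\mu$. The circle then defines a circular cut. It meets the projections of our $m$ edges in $s\leq192\sqrt N$ points in total.

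Suppose that $m_i$ of the points of weight $1$, and $w_i$ of the ends of $S$, lie in $S_i$. Define $\lambda_i$ by $\lambda_iN=m_i+w_iw^{3/4}$. Then $\lambda_1+\lambda_2=1$ and $\frac1{10}\leq\lambda_i\leq\frac9{10}$. If an edge meets $S_i$ while its chosen point is on the other side, then its projection meets the circle. Hence $m(S_i)\leq m_i+s$. Also $w(S_i)\leq w_i+s=O(N^{4/7})$. By the mean value theorem,
\[
(w_i+s)^{7/4}\leq w_i^{7/4}+\tfrac74s(w+s)^{3/4}\leq w_iw^{3/4}+O\big(N^{1/2+3/7}\big).
\]
Adding the two estimates gives $N(S_i)\leq\lambda_iN+O(N^{13/14})$.
\end{proof}

In the last two proofs we use a standard fact. Let a semi-algebraic set be defined by polynomials whose coefficients are algebraic over a field $k$. If it contains a point whose coordinates are algebraically independent over $k$, then it contains a neighbourhood of that point, because no non-zero defining polynomial vanishes there. The class of such sets is closed under Boolean operations, projections, closures and taking connected components \cite{BPR}.

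\begin{proof}[Proof of Lemma \ref{lem:partition}]
Apply Theorem \ref{thm:guth} to the lines spanned by the edges in $E$. The field $k$ generated by the coefficients of $G$ has transcendence degree at most $\binom{D+3}{3}\leq4D^3$ over $\Q$. Call an edge \emph{exceptional} if the six coordinates of its vertices are algebraically dependent over $k$.

If $t$ exceptional edges are pairwise disjoint, then comparing transcendence degrees over $\Q$ gives $6t\leq4D^3+5t$. Each edge shares a vertex with two others, so there are at most $12D^3$ exceptional edges.

Let $E_W$ consist of the edges in $E$ that are exceptional or meet $W$. It has the stated size. The segments that miss $W$ form a semi-algebraic subset of $\R^6$ of the kind described above. So every edge in $E\setminus E_W$ lies in the interior of this subset.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cells}]
Regard the square-free part of $P$ as a polynomial in $z$. Let $\delta_zP\in\R[x,y]$ be the product of its leading coefficient and its discriminant, where the discriminant is $1$ in degrees $0$ and $1$. Then $\delta_zP\neq0$ and $\deg\delta_zP\leq2(\deg P)^2$. The complex zeros of $\delta_zP$ are the points at which the leading coefficient vanishes or a multiple root appears. Two consequences follow.
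\begin{itemize}
\item Over a connected set on which $\delta_zP\neq0$, the real roots of $P$ form a fixed number of continuous functions with disjoint graphs.
\item If every irreducible factor of $P$ divides $P'$, then every complex zero of $\delta_zP$ is a zero of $\delta_zP'$. So every irreducible factor of $\delta_zP$ divides $\delta_zP'$.
\end{itemize}
Define $\delta_y$ on $\R[x,y]$ in the same way, and put $F_P=P\cdot\delta_zP\cdot\delta_y\delta_zP$. The cells of $P$ are the components of $\R^3\setminus Z(F_P)$. They are obtained by dividing at the roots of $\delta_y\delta_zP$, then along the root functions of $\delta_zP$, and then along those of $P$. In particular they are prisms.

The polynomial $P'$ has at most $(8d^4+1)(2d^2+1)(d+1)$ cells, and $Z(F_P)\subset Z(F_{P'})$. This proves the first statement. At each of the three levels, the roots for $P$ are among the roots for $P'$. So a cell of $P$ is divided into cells of $P'$ by inserting the additional roots one at a time, first in $x$, then in $y$, then in $z$. Each insertion divides a prism into two, and all these prisms have their boundaries in $Z=Z(F_{P'})$.

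Now let $L$ be generic. Each of the following events has empty interior in the space of vertex positions, and therefore does not occur:
\begin{itemize}
\item an edge is vertical, or the projections of two edges overlap in a segment;
\item a vertex lies on $Z$, or a point of $L\cap Z$ lies on a vertical line with another point of $L$;
\item an edge meets $Z$ at a point where $Z$ is not a smooth surface, or is tangent to $Z$;
\item an edge meets $\overline\Sigma\setminus\Sigma$, where $\Sigma$ is one of the dividing surfaces. This set has dimension at most one.
\end{itemize}
So each edge meets $Z$ in at most $\deg F_{P'}=O(d^4)$ points. These are regular, and at each of them $L$ passes from one side of $Z$ to the other.

Suppose that such a point lies on the boundary of one of our prisms $\sigma$. Then it lies on the floor, on the ceiling, on one of the surfaces $y=f_\pm(x)$ with $x\in I$, or on a plane $x=\text{const}$ through an end of $I$. That surface is contained in $Z$, so it coincides with $Z$ near the point, and $\sigma$ lies on only one side of it. Hence $\sigma$ is transverse. If $\Sigma$ divides $\sigma$, then $\overline\Sigma\cap\partial\sigma\subset\overline\Sigma\setminus\Sigma$, which $L$ misses. So every division is a prismatic cut.
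\end{proof}

\end{document}
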